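\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rexp}{\R_{\exp}}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Q.E. for the reals with exponentiation]{Quantifier elimination
for the reals with exponentiation in triply exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Wilkie proved that every formula is equivalent, over the real
exponential field, to an existential formula. His proof is
model-theoretic and gives no procedure. We give a procedure that runs
in triply exponential time, and in doubly exponential time for a single
block of universal quantifiers. It runs in polynomial time when the
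numbers of variables, quantifiers and exponentials are fixed. The
triply exponential bound also holds for full quantifier elimination in
a language with names for the nonsingular solutions of exponential
systems. No oracle and no number-theoretic hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Rexp$ be the field of real numbers in the language
$0,1,+,-,\times,<,\exp$. Tarski \cite{tarski} asked whether his
decision method for the real field extends to this structure. The
central result about it is Wilkie's theorem \cite{wilkie} that every
formula is equivalent to an existential one. The proof uses Robinson's
test. It does not say how the existential formula is to be found, or
how long it has to be.

The same situation arose for the real field with a predicate for
$2^\Z$. Van den Dries \cite{vdd85} proved quantifier elimination by
model theory, and Avigad and Yin \cite{ay} then supplied an explicit
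procedure. Their time bound is a tower of exponentials even for one
quantifier, and they asked for elementary bounds. Gallego-Hern\'andez
and Mansutti \cite{gm} obtained such bounds for existential sentences.
Here we take up the same question for the exponential function itself.
(Neither of the two structures is a reduct of the other.)

We show that an existential equivalent of a formula of length $L$ can
be computed in time
\[
2^{2^{2^{O(L)}}}
\]
on an ordinary Turing machine. In particular, the whole first-order
theory of $\Rexp$ reduces, within this time, to the question whether a
single equation $P(x_1,\dots,x_n,e^{x_1},\dots,e^{x_n})=0$ has a real
solution. We do not obtain a time bound for that last question. Our
procedure never has to determine the sign of a transcendental constant,
which is why it needs no number theory.

Macintyre and Wilkie \cite{mw} showed that the theory of $\Rexp$ is
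decidable if Schanuel's conjecture holds. Under the same hypothesis,
Berarducci and Gallinaro \cite{bg} found a natural axiomatization. A
proof of the conjecture has recently been reported (see
\cite[Section 3.1]{report}); we have not examined it and do not use it.
Decidability allows existential equivalents to be found by search, but
gives no explicit bound on the search. On the quantitative side,
Berarducci and Servi \cite{bs} gave recursive bounds on the number of
connected components of a definable set. Gabrielov and Vorobjov
\cite{gv01} gave a complement algorithm for Pfaffian functions
restricted to compact boxes, on a real-number machine with an oracle for
consistency. McCallum and Weispfenning \cite{mcw} decided sentences in
which only the outermost variable is exponentiated. The closest recent
work is that of Binyamini, Carmon and Novikov \cite{bcn}, who prove
sharp o-minimality and a sharp theorem of the complement for $\Rexp$
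expanded by the restricted elementary functions. Sharp bounds are
polynomial in the degrees when the numbers of variables and quantifiers
are fixed. Our concern is an explicit elementary dependence on those
numbers as well, achieved by an algorithm that stays in the original
language and introduces no real parameters.

Section~\ref{first:section} states the theorem and its two main lemmas,
and reduces arbitrary conditions to nonsingular systems of equations.
Section~\ref{growth:section} contains the geometric work. It shows that
the limits of a function along an exponential curve can be located
without increasing the number of exponentials. In
Section~\ref{exp:section} we use this to remove exponentials from a
universal formula one at a time, and in Section~\ref{nested:section} we
use it to handle nested quantifiers. Section~\ref{complexity:section}
adds up the costs.

\section{The first step}
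\label{first:section}

Letters such as $x,y,z$ usually denote tuples. An \emph{exponential
polynomial} is a polynomial with integer coefficients in some variables
and their exponentials. A \emph{condition} is a boolean combination of
formulas $h=0$ and $h>0$, where the $h$ are exponential polynomials. In
notation like $\theta(y;z)$, the $y$ are \emph{parameters} and the $z$
are \emph{unknowns}. The unknowns that occur under $\exp$ are the
\emph{exponents}. Exponentials of parameters are treated as further
parameters.

A zero of a tuple $f(y;z)$ of exponential polynomials is \emph{regular}
if their differentials with respect to $z$ are independent there. We
call $f$ a \emph{system} if it has as many entries as unknowns, and then
write $J_f$ for its Jacobian determinant. A \emph{root} of a system is a
regular real zero, and a \emph{value} is the first coordinate of a root.
For each $y$ there are finitely many roots, by (K) below. Let
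$r_{f,j}(y)$ be the $j$th smallest value of $f$ at $y$, or $0$ if there
are fewer than $j$ values. We call these the \emph{root functions}; the
length of the symbol $r_{f,j}$ includes that of $f$.

Formulas are built with $\land,\lor,\lnot,\exists,\forall$, and
equivalence means equivalence in $\Rexp$. The \emph{format} of a formula
is the total number of its free variables, quantifiers, and occurrences
of $\exp$. We will prove the following.

\begin{theorem}
\label{main:thm}
Let $\ph$ be a formula of length $L$ and format $F$.
\begin{enumerate}
\item If $\ph$ is universal, an equivalent existential formula can be
computed in time $L^{2^{F^{O(1)}}}$.
\item In general, an equivalent existential formula can be computed in
time $L^{2^{2^{O(F)}}}$.
\item Within the time in \textup{(2)}, one can also compute an
equivalent quantifier-free formula in the language expanded by the root
functions.
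\end{enumerate}
\end{theorem}

When the input is a condition or a tuple of exponential polynomials, $F$
denotes its number of variables and $L$ its length. Polynomials are
written out, with coefficients in binary and degrees in unary. We always
take $F,L\geq2$. A quantity is \emph{moderate} if it is at most
$L^{2^{p(F)}}$, for a polynomial $p$ that depends neither on the input
nor on the values of the parameters. Moderate bounds can be composed
polynomially many times in $F$, provided the number of variables stays
polynomial in $F$. Until Section~\ref{nested:section}, ``compute'' means
``compute in moderate time.''

The theorem rests on two lemmas.

\begin{lemma}
\label{main:lemma:one}
Let $\theta(y;z)$ be a condition with $F$ variables and $n\geq1$
exponents. One can compute an equivalent of $\forall z\,\lnot\theta$
that is built, using $\land$, $\lor$ and $\exists$, from quantifier-free
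formulas and formulas $\forall z'\,\lnot\theta'(y';z')$, where each
condition $\theta'$ has at most $F+O(1)$ variables and at most $n-1$
exponents.
\end{lemma}

\begin{lemma}
\label{main:lemma:two}
Let $\psi(y,c)$ be a formula of length $L$ and format $F$, with $c$ a
single variable. In time $L^{2^{2^{O(F)}}}$ one can produce a list of
systems, with parameters $y$ and $2^{O(F)}$ unknowns, such that the
following holds for every $y$. The values of the systems include all
boundary points of $\{c:\psi(y,c)\}$, a point of this set if it is
nonempty, and a point of its complement if that is nonempty.
\end{lemma}

We use three known results throughout.
\begin{itemize}
\item[(Q)] A formula of length $L$ and format $F$ without $\exp$ can be
put in quantifier-free disjunctive normal form in time $L^{2^{O(F)}}$
\cite{collins}, \cite[Chapters 13, 14]{bpr}.
\item[(K)] A system of degree at most $d$ in $N$ unknowns, even with
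arbitrary complex coefficients, has at most $(2d)^{O(N^2)}$ regular
complex zeros whose exponents have imaginary parts in $(-1,1)$. This is
Khovanskii's bound \cite{khovanskii} applied to real and imaginary
parts. These are Pfaffian, with a chain consisting of $e^a$,
$\tan(b/2)$, $\cos^2(b/2)$ for each exponent $a+ib$.
\item[(O)] $\Rexp$ is o-minimal \cite{wilkie}. We use only standard
qualitative consequences of this \cite{vdd98}, such as the existence of
limits along definable paths.
\end{itemize}

The first step replaces conditions by systems. The argument follows
Wilkie \cite[Section 5]{wilkie}, with multiplicity bounds used as by
Gabrielov and Vorobjov \cite{gv95}.

\begin{lemma}
\label{mult:lemma}
Let $p$ be a regular zero of $f$, and let $M$ be the manifold defined by
$f$ near $p$. If an exponential polynomial $h$ does not vanish
identically on $M$ near $p$, its order at $p$ along $M$ is moderate.
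\end{lemma}

\begin{proof}
Suppose the order is $\mu\geq1$. Cut $M$ transversally by affine
equations to get a smooth curve through $p$ on which $h$ still has order
$\mu$. For small $\varepsilon\neq0$, the equation $h=\varepsilon$ has
$\mu$ simple solutions near $p$ on the complexified curve. Apply (K).
\end{proof}

\begin{proposition}
\label{root:prop}
From a condition $\theta(y;z)$ one can compute a list of systems
$f(y;z,w)$, with one new unknown and no new exponents, such that for
every $y$, each connected component of $\{z:\theta(y;z)\}$ contains the
$z$-part of a root of a listed system.
\end{proposition}

\begin{proof}
Put $\theta$ in disjunctive normal form by (Q), treating the
exponentials as variables. It suffices to handle one disjunct
$\bigwedge g_i=0\land\bigwedge h_i>0$. Let
\[
P=\sum g_i^2+\Bigl(w\prod h_i-1\Bigr)^2 .
\]
The signs of the $h_i$ are constant on each connected component $Z$ of
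$\{P=0\}$, so it suffices to find a root in every such $Z$. Rename
$(z,w)$ as $z\in\R^N$. For $j=0,\dots,N$ we construct a list
$\mathcal L_j$ of $j$-tuples such that each $Z$ contains a regular zero
of a member of $\mathcal L_j$. We start with the empty tuple.

Let $f\in\mathcal L_j$ with $j<N$, let $J$ be a $j\times j$ minor of its
Jacobian matrix ($J=1$ if $j=0$), and let $M=\{f=0,\ J\neq0\}$. The
$N-j$ unknowns not used in the minor are local coordinates on $M$.
Cramer's rule gives derivations $\delta_1,\dots,\delta_{N-j}$, with
exponential polynomials as coefficients, which restrict on $M$ to $J$
times the coordinate derivations. For $c$ equal to $0$ or a standard
basis vector, put $\phi_c=|z-c|^2+J^{-2}$. Let $\mathcal H$ consist of
$P$ and the exponential polynomials $J^3\delta_i\phi_c$. Put into
$\mathcal L_{j+1}$ all tuples
\[
(f,\ \delta_1^{\alpha_1}\cdots\delta_{N-j}^{\alpha_{N-j}}h),
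\qquad h\in\mathcal H,
\]
with $|\alpha|$ at most the bound of Lemma~\ref{mult:lemma}. Do this for
every $f$ and $J$. Each of the $N$ stages takes time moderate in the
output of the previous one.

Suppose $Z$ meets $M$. We claim that some $h\in\mathcal H$ vanishes at a
point $p\in Z\cap M$, but not identically on $M$ near $p$. If $P$ does
not serve, then by analyticity $Z$ contains a connected component $M_0$
of $M$. Since $M_0$ has positive dimension, some $\phi_c$ is nonconstant
on it. The sublevel sets of $\phi_c$ on $M$ are compact, so $\phi_c$
attains a minimum on $M_0$. At that point a suitable
$J^3\delta_i\phi_c$ serves.

Let $\mu\geq1$ be the order of $h$ at $p$ along $M$. One of the listed
derivatives with $|\alpha|=\mu-1$ has order exactly one. Hence $p$ is a
regular zero of a member of $\mathcal L_{j+1}$.
\end{proof}

\begin{corollary}
\label{finite:cor}
Suppose that, for a given $y$, the set
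$\{b\in\R:\exists a\,\theta(y;b,a)\}$ is finite. Then each of its
elements is a value of a system in the list computed from $\theta$. In
particular, its cardinality is moderate.
\end{corollary}

\begin{proof}
The coordinate $b$ is constant on each connected component of the set
defined by $\theta$. The last assertion follows from (K).
\end{proof}

\section{Reasoning about rates of growth}
\label{growth:section}

A \emph{curve} is a tuple $f(y;z)$ with one entry fewer than it has
unknowns. For fixed $y$, its regular real zeros form a one-dimensional
manifold $C$. Let $\Delta$ be the sum of the squares of the maximal
minors of the Jacobian matrix. The function
\[
\nu=1+|z|^2+1/\Delta
\]
is proper on $C$. By (O), for large $R$ the set $C\cap\{\nu>R\}$ is a
finite union of definable rays, which we call the \emph{ends} of $C$.
Along an end, every definable function has a limit in
$\R\cup\{\pm\infty\}$. A \emph{limit value} of an unknown $b$ is a
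finite limit of $b$ along an end. Equivalently, it is a finite limit of
$b$ along a sequence in $C$ on which $\nu\to\infty$. This section is
devoted to the following result.

\begin{proposition}
\label{limit:prop}
Given a curve $f(y;z)$ with $n$ exponents, and one of its unknowns $b$,
one can compute a condition $\theta(y;\beta,a_1,\dots,a_n)$, in which
$\beta$ is not an exponent, such that for every $y$ the set
$\{\beta:\exists a\,\theta\}$ is finite and contains all limit values of
$b$.
\end{proposition}

A key observation in \cite{ay} is that if a polynomial vanishes, two of
its monomials have comparable size. We need a version for exponential
varieties. It is a quantitative form of the valuation inequality of
\cite{wilkie}, and the proof uses the degenerations familiar from the
study of logarithmic limit sets \cite{bergman}. The \emph{height} of an
integer vector is the largest absolute value of its entries. Logarithms
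of tuples are taken coordinatewise.

\begin{lemma}
\label{slope:lemma}
Let $f$ be a tuple of $N-s$ exponential polynomials in $N$ unknowns,
where $s\geq1$, and let $u_0,\dots,u_s$ be distinct unknowns. There is a
moderate $H$ with the following property. Fix the parameters, and take a
sequence of regular real zeros along which the exponents are bounded and
the $u_j$ are nonzero. Then for some nonzero $q\in\Z^{s+1}$ of height at
most $H$, the sum $\sum q_j\log|u_j|$ is bounded along a subsequence.
\end{lemma}

\begin{proof}
Let $d\geq1$ bound the degree of $f$, and let $H$ be the bound in (K)
for $N$ unknowns and degree $(N+1)d$. Suppose the conclusion fails.
After passing to a subsequence, each of the sums in question tends to
$+\infty$ or to $-\infty$, and each unknown has a finite or infinite
limit.

Use the coordinate $\zeta_i=z_i-\lim z_i$ if the limit is finite, and
$\zeta_i=1/z_i$ otherwise. All exponents are of the first kind. Clearing
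denominators, we get a tuple $\tilde f(\zeta)$ of exponential
polynomials with real coefficients and degree at most $(N+1)d$, and a
sequence of regular zeros tending to $0$. We may assume that one maximal
minor $J$ of the Jacobian matrix is nonzero throughout. Each $|u_j|$
tends to $0$ or $\infty$, so after inverting some of them we may assume
that $u_j=\zeta_j$ for $j=0,\dots,s$.

Consider the semianalytic set of pairs $(\zeta,\eta)$ such that
$\tilde f=0$, $J\neq0$, all $u_j\neq0$, and $|u^q|<\eta$ for each $q$ of
height at most $H$ whose sum tends to $-\infty$. The origin is in its
closure. By the curve selection lemma \cite{loj}, an analytic arc
$(\gamma(\tau),\eta(\tau))$ starts at the origin and lies in this set
for small $\tau>0$. Let $\kappa_i\geq1$ be the order of $\gamma_i$ at
$0$, taking $\kappa_i=1$ if $\gamma_i=0$. Write $\tau^\kappa\xi$ for
$(\tau^{\kappa_i}\xi_i)_i$, and let
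$c=\lim_{\tau\to0}\tau^{-\kappa}\gamma(\tau)$. Then $c_0,\dots,c_s$ are
nonzero, and
\begin{equation}
\label{weights:eq}
\sum_{j=0}^s q_j\kappa_j\neq0
\quad\text{for all nonzero $q$ of height at most $H$.}
\end{equation}

We now pass to complex analytic sets; see \cite{chirka} for the standard
facts used. The set
\[
Y^\circ=\{(\tau,\xi)\in\C\times\C^N:\ \tilde f(\tau^\kappa\xi)=0,\
\tau J(\tau^\kappa\xi)\neq0\}
\]
is a manifold of dimension $s+1$ and a difference of analytic sets. Its
closure $Y$ is therefore analytic of pure dimension $s+1$, and
$Y\setminus Y^\circ$ has dimension at most $s$. The fiber
$Y_0=\{\xi:(0,\xi)\in Y\}$ contains $c$, has pure dimension $s$, and is
invariant under $\xi\mapsto\lambda^\kappa\xi$ for
$\lambda\in\C^\times$. By this invariance, $Y_0$ is defined by the
weighted homogeneous parts of its local equations at $0$. These parts
are polynomials, since the weights are positive. So $Y_0$ is algebraic.

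We claim that its degree $D$ is at most $H$. Choose a linear map
$A\colon\C^N\to\C^s$ and a point $v_0$ with exactly $D$ preimages in
$Y_0$. The map $\pi(\tau,\xi)=(\tau,A\xi)$ from $Y$ to $\C^{s+1}$ has a
finite fiber over $(0,v_0)$. Since $Y$ has pure dimension $s+1$, the map
is open at each point of this fiber. Thus every $(\tau,v)$ close to
$(0,v_0)$ has preimages close to each of these $D$ points. By Sard's
theorem we can choose $(\tau,v)$ to be a regular value of $\pi$ on
$Y^\circ$ that lies outside $\pi(Y\setminus Y^\circ)$. Then $\tau\neq0$,
and the system
\[
\tilde f(\zeta)=0,\qquad A(\tau^{-\kappa}\zeta)=v
\]
has at least $D$ regular complex zeros near $0$. By (K), $D\leq H$.

A linear image in $\C^{s+1}$ of an algebraic set of dimension $s$ and
degree $D$ lies in a hypersurface of degree at most $D$ \cite{heintz}.
So some nonzero polynomial of degree at most $H$ vanishes at
$(\lambda^{\kappa_0}c_0,\dots,\lambda^{\kappa_s}c_s)$ for all $\lambda$.
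Since the $c_j$ are nonzero, two of its monomials have the same weight.
This contradicts (\ref{weights:eq}).
\end{proof}

For $H\geq1$ and $R\geq0$, an \emph{$(H,R)$-chamber} is a connected
component of
\[
\{u\in\R_{>0}^s:\ |q\cdot\log u|>R
\text{ for all nonzero $q\in\Z^s$ of height at most $H$}\}.
\]
A chamber is determined by the signs of the numbers $q\cdot\log u$,
because fixing these signs gives a set that is convex in logarithmic
coordinates.

\begin{lemma}
\label{chamber:lemma}
For every condition $\theta(y,u;z)$ in which $u$ does not occur under
$\exp$, there is a moderate $H$ with the following property. Fix $y$,
and suppose the exponents are bounded on $\{(u,z):\theta\}$. Then for
some $R$, the set $W=\{u\in\R_{>0}^s:\exists z\,\theta\}$ contains every
$(H,R)$-chamber that it meets. The same then holds for any larger $H$
and $R$.
\end{lemma}

\begin{proof}
Let $A$ bound the absolute values of the exponents. Apply
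Proposition~\ref{root:prop} with parameters $(y,u)$. For each listed
system $f$, and each $h$ that is either $1$ or occurs in $\theta$, form
the system $f_h=(f,\ w'hJ_f-1)$ with a new unknown $w'$.

Let $u^*\in\R_{>0}^s$ be a boundary point of $W$. We claim that some
$f_h$ has roots of arbitrarily large norm, over points arbitrarily close
to $u^*$, with exponents bounded by $A+1$. For some $f$, there is a
sequence of roots that satisfy $\theta$ and lie over points tending to
$u^*$. If these roots or the numbers $1/J_f$ are unbounded, take $h=1$.
Otherwise a subsequence converges to a root over $u^*$. The implicit
function theorem extends this root to an analytic branch over a
neighborhood of $u^*$, and the subsequence eventually lies on the
branch. If every $h$ in $\theta$ had constant sign on the branch near
$u^*$, then $u^*$ would be interior to $W$. So some $h$ vanishes at the
limit root but not identically near it on the branch. This $h$ proves
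the claim.

Let $H$ be the largest bound from Lemma~\ref{slope:lemma} for the tuples
$f_h$, with $u$ now counted among the unknowns. If no $R$ works, there
are boundary points $u^{(k)}$ such that
$|q\cdot\log u^{(k)}|\to\infty$ for all nonzero $q$ of height at most
$H$. By the claim, over some $u$ with $|\log u-\log u^{(k)}|\leq1$ there
is a root with a coordinate $u_0$ satisfying
\[
\log|u_0|>k+H\sum_{j=1}^s|\log u_j|.
\]
Pass to a subsequence on which the system and the choice of coordinate
are fixed. Then $u_0,u_1,\dots,u_s$ contradict Lemma~\ref{slope:lemma}.
\end{proof}

Next we treat ends on which the exponents are bounded. The idea of
substituting Taylor polynomials at the limit point is due to Gabrielov
\cite{gabrielov}.

\begin{lemma}
\label{bounded:lemma}
Proposition~\ref{limit:prop} holds if one asks only for the limit values
along ends on which all exponents are bounded.
\end{lemma}

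\begin{proof}
Let $x$ be the exponents and $N$ the number of unknowns. Suppressing
$y$, write $f=P(z,e^x)$ and $\Delta=D(z,e^x)$, where $P$ and $D$ have
degree at most $d\geq1$.

Suppose $x\to a$ along an end. Unless $x$ is eventually constant, adjoin
unknowns for $\nu$ and $|x-a|^2$ and apply Lemma~\ref{slope:lemma} with
$s=1$. Since $\nu\to\infty$ and $|x-a|\to0$, we find that
$|x-a|^{2q}\nu^{q'}$ is bounded along a sequence going out the end, for
some $1\leq q,q'\leq H$. In either case there are points on the end,
with $\nu$ arbitrarily large, at which $|x-a|^{4H}\nu\leq1$.

Put $K=2dN+2d+2$, and let $T$ be the Taylor polynomial of $\exp$ at $0$
of degree $4HK$. Let $\theta(y;\beta,a)$ say that for every $\eta>0$
there are $z$, $X$ and $t>1/\eta$ such that
\begin{gather*}
P(z,X)=0,\qquad D(z,X)>0,\qquad t=1+|z|^2+1/D(z,X),\qquad
|b-\beta|<\eta,\\
|x-a|^{4H}t\leq1,\qquad
|X_i-e^{a_i}T(x_i-a_i)|\leq t^{-K}\quad(1\leq i\leq n).
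\end{gather*}
This is a formula of ordered fields in $y,\beta,a,e^a$, with $O(F)$
variables and moderate length. By (Q) we can convert it to a condition.
At the points found above, with $X=e^x$ and $t=\nu$, the Taylor
remainder is $o(t^{-K})$. So each limit value in question satisfies
$\exists a\,\theta$.

For finiteness, we show that every $\beta$ satisfying
$\exists a\,\theta$ is a limit value. Fix $y$ and $a$, and take
witnesses with $\eta\to0$. Then $x\to a$ and $X-e^x=O(t^{-K})$. Hence
$f(z)$ and $\Delta(z)-D(z,X)$ are $O(t^{d-K})$, and eventually
$\Delta(z)\geq1/(2t)$. On the unit ball around $z$, the first and second
derivatives of $f$ and $\Delta$ are $O(t^d)$. By Cramer's rule, some
maximal square submatrix of the Jacobian matrix at $z$ has an inverse of
norm $O(t^{dN})$. Freeze the remaining unknown. Since
\[
(t^{dN})^2\cdot t^d\cdot t^{d-K}\to0,
\]
the Newton--Kantorovich theorem gives a zero $z'$ of $f$ with
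$|z'-z|=O(t^{dN+d-K})$. Then $\Delta(z')-D(z,X)=o(1/t)$, whereas
$D(z,X)\geq1/t$. So $z'$ is regular and $\nu(z')/t\to1$. The coordinate
$b$ of $z'$ tends to $\beta$, as required.
\end{proof}

On a general end, some integer linear forms in the exponents are bounded
and others are not. The bounded forms can have arbitrarily large height,
as the equation $x_2=yx_1$ shows. We therefore keep only those below a
suitable gap in the heights.

\begin{lemma}
\label{gap:lemma}
Let $H_0=1\leq H_1\leq\dots\leq H_{2n+1}$. Let $x_1,\dots,x_n$ and
$X_1,\dots,X_n>0$ be definable functions on a ray, with each
$\log X_i-x_i$ bounded. There are $j\leq2n$ and independent vectors
$B=(\ell_1,\dots,\ell_m)$ in $\Z^n$, of height at most $H_j$, such that
each $\ell_i\cdot x$ is bounded along the ray and the following holds.
If $m<n$, there are a set $I$ of $n-m$ indices and a vector $\ell_0$ of
height at most $H_j$ such that, for every $R$, the point
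\[
u=(\ell_0\cdot x,\ (X_i)_{i\in I})
\]
eventually stays in one $(H_{j+1},R)$-chamber of $\R_{>0}^{n-m+1}$.
\end{lemma}

\begin{proof}
Among the vectors $\ell$ of height at most $H_j$, consider the rank of
those with $\ell\cdot x$ bounded, and the number of different orders of
growth of $\ell\cdot x$ for the others. Both numbers are nondecreasing
in $j$. Both are at most $n$, since forms with different orders of
growth are independent. Choose $j\leq2n$ such that neither changes from
$j$ to $j+1$. Let $B$ be a maximal independent family of vectors of
height at most $H_j$ with bounded forms.

If $m<n$, choose $I$ so that the corresponding standard vectors complete
$B$ to a basis of $\Q^n$. The $x_i$ with $i\in I$ are unbounded. Among
the forms of height at most $H_j$ that tend to $+\infty$, let
$\rho=\ell_0\cdot x$ have the least order of growth. If the conclusion
fails, then
\[
q_0\log\rho+\sum_{i\in I}q_ix_i
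\]
is bounded for some nonzero $q$ of height at most $H_{j+1}$. If $q_0=0$,
we have a bounded form outside the span of $B$. If $q_0\neq0$, we have
an unbounded form that grows more slowly than $\rho$. Both contradict
the choice of $j$.
\end{proof}

Given $f=P(z,e^x)$ and vectors $B$, $\ell_0$ as above, the
\emph{relaxation} $f^B$ consists of the equations
\[
P(z,X)=0,\qquad \rho=\ell_0\cdot x,\qquad
x'_i=\ell_i\cdot x,\quad X^{\ell_i}=e^{x'_i}\quad(1\leq i\leq m),
\]
with denominators cleared, in the unknowns $z,X,\rho,x'$. Its exponents
are the $x'_i$. The excess of unknowns over equations is larger by $n-m$
than it is for $f$. Put $\omega_i=dX_i/X_i-dx_i$. A zero of $f^B$ with
all $X_i>0$ is regular whenever the entries of $dP$ and
$\omega_1,\dots,\omega_n$ are independent there. Indeed, modulo the
linear equations, the differential of $X^{\ell_i}-e^{x'_i}$ is a nonzero
multiple of $\ell_i\cdot\omega$. In particular, regular zeros of $f$
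give regular zeros of $f^B$.

\begin{proof}[Proof of Proposition~\ref{limit:prop}]
Suppose $b\to\beta$ along an end. Apply Lemma~\ref{gap:lemma} with
$X=e^x$. We take $H_{j+1}\geq H_j$ to be a bound from
Lemma~\ref{chamber:lemma} for the conditions defining $W_0$ and
$W_\delta$ below, valid for all $B$ and $\ell_0$ of height at most
$H_j$. These conditions have $O(F)$ variables, and $a,\beta,\delta$
enter them as parameters. So $H_{2n+1}$ is moderate. If $m=n$, the
exponents are bounded and Lemma~\ref{bounded:lemma} applies to $f$.

Suppose $m<n$, and put $s=n-m+1$. The regular zeros of $f^B$ form a
manifold $Z$ of dimension $s$, and our end lifts to $Z$. Along it, $x'$
has a finite limit $a$. Regard $f^B$ as a system with
$u=(\rho,(X_i)_{i\in I})$ among the parameters, and let $J$ be its
Jacobian determinant. Thus $J=0$ defines the critical points of $u$ on
$Z$. For $\delta>0$, let $W_0$ and $W_\delta$ be the sets of
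$u\in\R_{>0}^s$ attained on
\[
Z\cap\{|x'-a|\leq1,\ J=0\}
\quad\text{and}\quad
Z\cap\{|x'-a|\leq1,\ J\neq0,\ |b-\beta|<\delta\},
\]
respectively. By Sard's theorem $W_0$ has measure zero. By
Lemma~\ref{chamber:lemma} it therefore misses all $(H_{j+1},R)$-chambers
for large $R$. So $J\neq0$ eventually on our end. By the same lemma,
each $W_\delta$ contains the $(H_{j+1},R)$-chamber that the end enters,
for some $R$ depending on $\delta$.

Let $\sigma_q$ be the eventual sign of $q\cdot\log u$ on the end, for
nonzero $q$ of height at most $H_{j+1}$. The inequalities
$\sigma_q\,q\cdot\kappa\geq1$ have a real solution $\kappa$. By Cramer's
rule they have an integer solution of height at most $s!\,H_{j+1}^s$.
For each $\delta$, the point $(\tau^{\kappa_1},\dots,\tau^{\kappa_s})$
then lies in $W_\delta$ for all large $\tau$. Consider the curve
\begin{equation}
\label{monomial:eq}
f^B=0,\qquad u_i=\tau^{\kappa_i}\quad(1\leq i\leq s),
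\end{equation}
with denominators cleared and with $\tau$ as a new unknown. Its zeros
with $J\neq0$ and $\tau>0$ are regular. We have found such zeros with
$\tau\to\infty$, $b\to\beta$ and $x'$ bounded. So $\beta$ is the limit
of $b$ along an end of (\ref{monomial:eq}) on which the exponents are
bounded.

The algorithm lists all choices of $B,\ell_0,I,\kappa$ within these
moderate bounds. It applies Lemma~\ref{bounded:lemma} to $f$ and to each
curve (\ref{monomial:eq}), and takes the disjunction of the results.
Each of these curves has at most $n$ exponents, and each contributes a
finite set for every $y$.
\end{proof}

\section{Eliminating an exponential}
\label{exp:section}

We now prove Lemma~\ref{main:lemma:one}. By
Proposition~\ref{root:prop}, $\forall z\,\lnot\theta$ holds if and only
if no root of any listed system satisfies $\theta$. For one system $f$,
this says that for some $r$, at most the bound in (K), there are $r$
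distinct roots that fail $\theta$, and $f$ has exactly $r$ roots. So it
suffices to express the last assertion in the required form. Following
Khovanskii \cite{khovanskii}, we drop one exponential equation and apply
Rolle's theorem on the resulting curve. Section~\ref{growth:section}
will let us turn his estimate into an exact count.

Suppressing $y$, write $f=P(z,e^x)$ with exponents $x_1,\dots,x_n$.
Write $J_f=J(z,e^x)$, where $J(z,X)$ is computed from $P$ by the rule
$\partial X_i/\partial x_i=X_i$. At a point with all $X_i\neq0$, we have
$J(z,X)\neq0$ exactly when the entries of $dP$ and
$\omega_1,\dots,\omega_n$ form a basis of the cotangent space. From now
on $X_i$ abbreviates $e^{x_i}$ for $i<n$, while $X_n$ is a new unknown.
Let $C$ be the set of $p=(z,X_n,w)$ such that
\[
P(z,X)=0,\qquad wX_nJ(z,X)=1,\qquad X_n>0 .
\]
The equations form a curve with $n-1$ exponents, all of whose zeros are
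regular. The set $C$ is a union of its components, and so is a closed
submanifold of the ambient space. The function
\[
g=\log X_n-x_n
\]
has differential $\omega_n$, so it is strictly monotone on each
component of $C$. Its zeros correspond bijectively to the roots of $f$.

\begin{lemma}
\label{form:lemma}
There is a moderate $H$ such that, on every end of $C$ on which $g$ is
bounded, $\ell\cdot x$ is bounded for some $\ell\in\Z^n$ of height at
most $H$ with last coordinate $\ell^{(n)}>0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{gap:lemma}, choosing the $H_j$ as before so that
Lemma~\ref{chamber:lemma} applies to the set $W$ below. Suppose every
vector in $B$ has last coordinate zero. Then $m<n$, and the end lifts to
the manifold $Z$ of regular zeros of $f^B$, which has dimension $n-m$.
Let $a$ be the limit of $x'$ on the end. Let
$W\subseteq\R_{>0}^{n-m+1}$ be the set of $u$ attained on
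$Z\cap\{|x'-a|\leq1\}$. It has measure zero, but it meets an
$(H_{j+1},R)$-chamber for every $R$. This contradicts
Lemma~\ref{chamber:lemma}. So some vector in $B$, or its negative, is as
required.
\end{proof}

Let $\mathcal G$ consist of the functions $\ell\cdot x$ and $X^\ell$ on
$C$, for all $\ell$ of height at most $H$ with $\ell^{(n)}>0$. They
determine $g$ through the identity
\begin{equation}
\label{g:eq}
X^\ell e^{-\ell\cdot x}=e^{\ell^{(n)}g}.
\end{equation}
Adjoin each member of $\mathcal G$ to the curve as a new unknown, one at
a time, and apply Proposition~\ref{limit:prop}. We obtain a finite set
$\Lambda$ that contains the finite limits of all members of $\mathcal G$
along all ends of $C$. It is defined, uniformly in $y$, by projecting a
condition with at most $n-1$ exponents.

Let $t(p)$ be the tangent vector to $C$ given by the signed maximal
minors of the Jacobian matrix. Let $\sigma(p)$ be the sign of
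\[
g(p)\cdot dg(t(p))\cdot\langle p,t(p)\rangle .
\]
Thus $\sigma(p)=1$ means that $|g|$ increases as one moves outward along
$C$ through $p$. Since $g$ has the sign of $X_n-e^{x_n}$, the value of
$\sigma(p)$ is described by quantifier-free formulas.

For a suitable moderate $M$, we claim that $f$ has exactly $r$ roots if
and only if there are $R,\delta>0$, $c_1<\dots<c_M$ and $d_1<\dots<d_M$
with the following properties.
\begin{enumerate}
\item[(a)] $\Lambda\subseteq\{c_1,\dots,c_M\}$, and
$c_{i+1}-c_i>\delta$ for all $i<M$.
\item[(b)] On $C\cap\{|p|\geq R\}$, the function $\langle p,t(p)\rangle$
has no zero, and no member of $\mathcal G$ takes any of the values
$c_i\pm\delta$.
\item[(c)] All coordinates of all points of $S=C\cap\{|p|=R\}$ are among
the $d_i$.
\item[(d)] For each $p\in S$ we have $g(p)\neq0$. Moreover, either
$\sigma(p)=1$, or there are $i$, $j$ and an $\ell$ as above such that,
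at $p$,
\[
|\ell\cdot x-c_i|<\delta,\qquad |X^\ell-c_j|<\delta,\qquad
(c_j-e^{c_i})\,g(p)\geq0 .
\]
\item[(e)] $\sum_{p\in S}\sigma(p)=2r$.
\end{enumerate}

Suppose first that these hold. By (b), each component of
$C\cap\{|p|\geq R\}$ is a ray that starts at some $p\in S$ and goes to
infinity. If $\sigma(p)=1$, then $g$ has no zero on this ray, by
monotonicity. Otherwise take $i,j,\ell$ from (d). By (b), $\ell\cdot x$
stays within $\delta$ of $c_i$ along the ray. Its limit belongs to
$\Lambda$, so by (a) the limit is $c_i$. In the same way, $X^\ell$ tends
to $c_j$. By (\ref{g:eq}) and (d), the limit of $g$ is zero or has the
sign of $g(p)$. Since $g$ is strictly monotone, it again has no zero on
the ray.

So all zeros of $g$ lie in $C\cap\{|p|\leq R\}$. This is a compact
one-dimensional manifold with boundary $S$. It contains no circles,
because $g$ has no critical points. On an arc with endpoints $p,p'$,
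either $g$ has one zero and $\sigma(p)+\sigma(p')=2$, or it has none and
$\sigma(p)+\sigma(p')=0$. By (e), there are exactly $r$ zeros.

Conversely, suppose there are exactly $r$ roots. By
Corollary~\ref{finite:cor}, $\Lambda$ has moderate cardinality. Choose
the $c_i$ and $\delta$ to satisfy (a). No $c_i\pm\delta$ belongs to
$\Lambda$, and by (O) the function $|p|^2$ has finitely many critical
values on $C$. So (b) holds for all large $R$. On an end where $|g|$
eventually increases, $\sigma$ is eventually $1$. On any other end, $g$
is bounded, and Lemma~\ref{form:lemma} gives an $\ell$ with
$\ell\cdot x$ bounded. By (\ref{g:eq}), $X^\ell$ is bounded too. Their
limits are some $c_i$ and $c_j$, and $c_j-e^{c_i}$ is zero or has the
eventual sign of $g$. So (d) holds for all large $R$. The points of $S$
are then regular solutions of the equations of $C$ together with
$|p|^2=R^2$. By (K) there are moderately many, and we can choose the
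$d_i$. Finally, (e) follows from the count just made. This proves the
claim.

It remains to write (a)--(e) in the required form. The inclusion in (a)
says that $\Lambda$ misses each of the $M+1$ open intervals determined
by the $c_i$. This is a conjunction of universal formulas with at most
$n-1$ exponents, and each conjunct mentions at most two of the $c_i$.
Clause (c) is treated in the same way, one coordinate at a time. Clause
(b) is a conjunction of such formulas, each mentioning $R$, $\delta$ and
at most one $c_i$. Thus every universal formula has $F+O(1)$ variables,
although the whole formula has many more.

Given (c), the points of $S$ are among the moderately many tuples formed
from the $d_i$, and membership in $S$ is quantifier-free. So (d) becomes
quantifier-free. For (e), introduce an existentially quantified variable
for each such tuple $p$, require it to be $\sigma(p)$ if $p\in S$ and
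$0$ otherwise, and add these variables. This completes the proof of
Lemma~\ref{main:lemma:one}.

\section{Eliminating nested quantifiers}
\label{nested:section}

The procedure of the last section introduces many existential variables.
Applying it to its own output, once for each alternation, would give a
tower of exponentials. We avoid this by finding test points for all
quantifiers in advance, in the manner of Ferrante and Rackoff \cite{fr}.
This section constructs the list in Lemma~\ref{main:lemma:two}, and the
next one bounds the running time.

By naming the argument of each occurrence of $\exp$ with a quantified
variable, we may assume that formulas are prenex, with $O(F)$ variables
and with a condition as matrix. Let $f(y,b;z)$ be a system, where $b$ is
a single variable. For fixed $y$, a \emph{branch} of $f$ at $\beta$ is
an analytic function $z(b)$, defined near $\beta$, such that each $z(b)$
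is a root. Every root at $\beta$ lies on a unique germ of a branch. We
allow the empty system, which has one root and Jacobian determinant $1$.

\begin{lemma}
\label{escape:lemma}
Let $f(y,b;z)$ be a system with $N$ unknowns, and let $h(y,b,z)$ be an
exponential polynomial. In moderate time one can compute a list
$\mathcal E(f,h)$ of systems with parameters $y$ and at most $N+3$
unknowns, with the following property. If $\beta$ is not a value of any
of them at $y$, then all roots of $f$ for $b$ near $\beta$ lie on the
finitely many branches at $\beta$, and $h$ has constant sign near
$\beta$ on each branch.
\end{lemma}

\begin{proof}
Consider the curves $(f,\ wJ_f-1)$ and $(f,\ whJ_f-1)$ in the unknowns
$b,z,w$. They have at most $N+1$ exponents. By
Proposition~\ref{limit:prop} and Corollary~\ref{finite:cor}, we can
compute systems with at most $N+3$ unknowns whose values include all
limit values of $b$ on these curves.

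Suppose $\beta$ is not such a limit value. By the first curve, the roots
of $f$ and the numbers $1/J_f$ stay bounded as $b\to\beta$. So roots can
accumulate only at roots over $\beta$, and the first assertion follows
from the implicit function theorem. By the second curve, $h$ cannot
vanish at $\beta$ on a branch without vanishing identically near $\beta$
on it.
\end{proof}

Put $a_0=3$ and $a_{k+1}=3a_k+1$.

\begin{lemma}
\label{branch:lemma}
Let $\ph(y,b,z)$ be a prenex formula with $k$ quantifiers, and let
$f(y,b;z)$ be a system with $N$ unknowns. One can effectively find a
list $\mathcal B(\ph,f)$ of systems with parameters $y$ and at most
$N+a_k$ unknowns, with the following property. If $\beta$ is not a value
of any of them at $y$, then the truth value of $\ph$ is constant near
$\beta$ on each branch of $f$ at $\beta$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k=0$, take the union of the lists
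$\mathcal E(f,h)$ for the exponential polynomials $h$ in $\ph$.

Now let $\ph$ be $\exists c\,\psi$ or $\forall c\,\psi$, where
$\psi(y,b,z,c)$ has $k$ quantifiers. Apply the inductive hypothesis to
$\psi$ and the empty system, with parameters $(y,b,z)$ and with $c$ in
the role of $b$. We get systems with at most $a_k$ unknowns, whose
values form a finite set $\Gamma$ containing the boundary of
$\{c:\psi\}$. The numbers
\[
0,\qquad c'\pm1,\qquad (c'+c'')/2\qquad(c',c''\in\Gamma)
\]
include all of $\Gamma$ and a point in each complementary interval. They
are the values of a list $\mathcal T(\psi)$ of systems with at most
$2a_k+1$ unknowns. Each of these consists of a linear equation for its
first unknown $c$, together with at most two of the systems just found,
in disjoint unknowns. Therefore the quantifier on $c$ can be restricted
to the values of the systems in $\mathcal T(\psi)$.

For $t\in\mathcal T(\psi)$, the pair $(f,t)$ is a system with parameters
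$(y,b)$ and Jacobian determinant $J_fJ_t$. Put
\[
\mathcal B(\ph,f)=\bigcup_{t\in\mathcal T(\psi)}
\bigl(\mathcal B(\psi,(f,t))\cup\mathcal E((f,t),1)\bigr).
\]
These systems have at most $N+(2a_k+1)+a_k=N+a_{k+1}$ unknowns.

Suppose $\beta$ is not one of their values, and let $z(b)$ be a branch
of $f$ at $\beta$. By Lemma~\ref{escape:lemma}, for $b$ near $\beta$ the
roots of $t$ at $(y,b,z(b))$ are given exactly by the finitely many
branches of $(f,t)$ that extend $z(b)$. By the inductive hypothesis,
$\psi$ has constant truth value near $\beta$ on each of these. Hence so
does $\ph$ on $z(b)$.
\end{proof}

For a formula $\psi(y,c)$, the list $\mathcal T(\psi)$ constructed in
this proof has the properties required in Lemma~\ref{main:lemma:two},
apart from the time bound.

\section{Complexity analysis}
\label{complexity:section}

Like the procedure in \cite{ay}, ours makes nested calls to quantifier
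elimination for real closed fields. This causes no tower, because each
call raises the length to a power that depends only on the number of
variables, and the number of variables in a call never depends on the
length.

\begin{proof}[Proof of Theorem~\ref{main:thm}(1)]
Name the arguments of $\exp$ by universally quantified variables, and
expand the polynomials. In time $L^{O(F)}$ this puts the formula in the
form $\forall z\,\lnot\theta$, with $O(F)$ variables and $n\leq F$
exponents. Apply Lemma~\ref{main:lemma:one}, then apply it separately to
each universal subformula of the result, and so on. After at most $n$
rounds the universal subformulas have no exponents, and (Q) eliminates
their quantifiers. What remains is built from quantifier-free formulas
by $\land$, $\lor$ and $\exists$, so its prenex form is existential.

Each round adds $O(1)$ variables to a universal subformula, so these
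always have $O(F)$ variables. Each round therefore raises the total
length, and the time, to a power $2^{F^{O(1)}}$. The same is true of all
the rounds together.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main:lemma:two}]
Only the time bound remains. The recursion in Lemma~\ref{branch:lemma}
has depth $O(F)$. Passing from $k+1$ quantifiers to $k$ adds at most
$2a_k+1$ variables, and $a_k=O(3^k)$. So every call has $2^{O(F)}$
variables. On an input of length $L'$, Lemma~\ref{escape:lemma} and the
other nonrecursive operations thus take time at most $(L')^{E_0}$, where
$E_0=2^{2^{O(F)}}$.

Suppose calls with $k$ quantifiers take time at most $(L')^{E_k}$, where
$E_k\geq E_0$. A call with $k+1$ quantifiers first produces
$\mathcal T(\psi)$, of total length $(L')^{O(E_k)}$. For each member it
then makes one recursive call and one call to Lemma~\ref{escape:lemma}.
This takes time $(L')^{O(E_k^2)}$. If $E_0$ is large enough, we can take
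$E_{k+1}=E_k^3$. Hence $E_k=E_0^{3^k}=2^{2^{O(F)}}$ for $k=O(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}(2) and (3)]
Put $\ph$ in prenex form with a condition as matrix. For each subformula
$Qc\,\psi(y,c)$, compute the list $\mathcal T(\psi)$. All these lists
are computed from the original subformulas, before any rewriting. By
(K), each has at most $M=L^{2^{2^{O(F)}}}$ values at any $y$.

For (3), work from the inside out. Replace $\exists c\,\psi$ by the
disjunction, and $\forall c\,\psi$ by the conjunction, of the formulas
$\psi(y,r_{t,j}(y))$ for $t\in\mathcal T(\psi)$ and $j\leq M$.

For (2), leave the existential quantifiers alone, and replace
$\forall c\,\psi(y,c)$ by
\[
\exists c_1<\dots<c_M\ \Bigl(\chi(y,c_1,\dots,c_M)\land
\bigwedge_{i\leq M}\psi(y,c_i)\Bigr).
\]
Here $\chi$ says that no system in $\mathcal T(\psi)$ has a value in any
of the $M+1$ open intervals determined by the $c_i$. It is a conjunction
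of formulas $\forall z\,\lnot\theta$, each with $2^{O(F)}$ variables and
length $L^{2^{2^{O(F)}}}$. The procedure of part (1) makes each conjunct
existential in time
\[
\Bigl(L^{2^{2^{O(F)}}}\Bigr)^{2^{2^{O(F)}}}=L^{2^{2^{O(F)}}}.
\]

In both cases, each of the $O(F)$ quantifiers multiplies the length by
at most $L^{2^{2^{O(F)}}}$. The total length and the running time are of
the same form.
\end{proof}

\begin{corollary}
From a sentence of length $L$ one can compute, in time
$2^{2^{2^{O(L)}}}$, an exponential polynomial that has a real zero if
and only if the sentence holds in $\Rexp$. Hence the theory of $\Rexp$
is decidable in elementary time if and only if the solvability of a
single exponential polynomial equation is.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main:thm}(2). Introduce unknowns for the values of
all subterms and for the truth values of all subformulas of the matrix.
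With further unknowns for inverses and square roots, their defining
relations become equations of bounded size. Take the sum of the squares.
\end{proof}

\begin{corollary}
A subset of $\R$ defined by a formula of length $L$ and format $F$, with
arbitrary real values for its parameters, has at most
$L^{2^{2^{O(F)}}}$ connected components. A real number defined by such a
formula without parameters is a coordinate of a nonsingular solution of
a system with integer coefficients, $2^{O(F)}$ unknowns, and length
$L^{2^{2^{O(F)}}}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{main:lemma:two} and (K) to the boundary points of the
set.
\end{proof}

Two questions remain. We do not know whether the third exponential in
Theorem~\ref{main:thm} is necessary. It comes from the tripling of the
number of unknowns in Lemma~\ref{branch:lemma}. Nor do we know an
explicit time bound for deciding whether one exponential equation has a
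real solution. That appears to require effective lower bounds for
nonzero exponential constants, in other words a quantitative form of
Schanuel's conjecture.

\end{document}
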